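\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\per}{\mathop{\rm per}}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\e}{{\rm e}}
\newcommand{\step}[1]{\medskip\noindent{\it #1.} --}
\begin{document}

\title{Thermal Properties of Interacting Bose Fields\\ from Nonnegative Permanents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Normally ordered thermal averages of lattice bosons with contact repulsion are expressed through permanents of nonnegative matrices, with an explicit error bound. The representation holds on any graph with unfrustrated hopping, for any trap, temperature, chemical potential and repulsion strength. It gives a randomised classical algorithm of polynomial cost, and a polynomial-time quantum algorithm that prepares the Gibbs state. We also prove that the canonical partition functions obey $Z_{N-r}Z_{N+r}\le (N+1)^2Z_N^2$. This carries the classical algorithm over to fixed particle number, and from there to the trapped one-dimensional gas in the continuum. The quartic oscillator serves as a check.
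\end{abstract}

\section{Introduction}

Beyond perturbation theory, the equilibrium state of a Bose gas is usually studied by writing it as a classical average and sampling that average. Plimak, Fleischhauer and Walls \cite{PFW} obtained such a representation of the normally ordered characteristic functional from a linear Ito equation in imaginary time. Related stochastic field methods were developed in \cite{CC,DDK}, and a mathematical treatment is reviewed in \cite{FKSS}. The weights in \cite{PFW} are complex, and their average fails to converge absolutely at strong coupling, even for one mode. Path-integral Monte Carlo methods \cite{Ceperley,worm} have positive weights, but come with no general bound on their running time.

In this paper we replace the Gaussian noise of \cite{PFW} by a noise whose average is the permanent of a nonnegative matrix. Such permanents can be approximated in polynomial time \cite{JSV}. We obtain thermal averages with guaranteed accuracy and polynomial cost throughout the phase diagram, in both the grand canonical and the canonical ensemble.

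To our knowledge, the best previous guarantees for this model are the following. Tong and Kuwahara \cite{TK} approximate the partition function above a threshold temperature, in quasi-polynomial time (almost polynomial for finite-range hopping); they do not restrict the sign of the hopping. Becker, Rouz\'e and Salzmann \cite{BRS} prepare the Gibbs state on a quantum computer at any temperature, with a time bound exponential in the number of sites.

More is known for spins $1/2$, which include hard-core lattice bosons. Bravyi and Gosset \cite{BG} reduced the partition function of XY ferromagnets to counting matchings, a strategy we follow. Rayudu and Takahashi \cite{RT} proved rapid mixing of a loop algorithm, and Chen and Liu \cite{CL} reached the Heisenberg ferromagnet. These partition functions sum over all magnetisations. Fixing the particle number at positive temperature needs a further ingredient, which is the inequality in the abstract. A zero-temperature counterpart, concavity of sector growth rates for stability-preserving semigroups, is due to Wei \cite{Wei}. Two of our tools are borrowed. Replacing a site by many copies in order to obtain a permanent was used for the classical XY model by Miao \cite{Miao}, and exchanging edges along alternating paths is standard in the theory of matchings \cite{HL,JS}.

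\section{General theory}

Consider bosons on $L$ sites, with
\begin{equation}
H=\sum_{x,y}h_{xy}a_x^\dagger a_y+\Phi,\qquad
\Phi=\frac12\sum_xU_xn_x(n_x-1).
\label{H}
\end{equation}
The matrix $h$ is real and symmetric, with $h_{xy}\le0$ for $x\ne y$. Its diagonal, which contains the trap and the chemical potential, is arbitrary. We assume $0<u\le U_x\le U$ and put $J=\max_x\sum_y|h_{xy}|$. The nearest-neighbour discretisation of the Hamiltonian of \cite{PFW}, with spacing $\ell$ in $d$ dimensions, has this form with $U_x=\kappa/\ell^d$.

The Taylor coefficients of the characteristic functional are thermal averages of
\begin{equation}
O=a^\dagger(\xi_1)\cdots a^\dagger(\xi_k)\,a(\zeta_1)\cdots a(\zeta_k),
\label{O}
\end{equation}
where $a^\dagger(\xi)=\sum_x\xi_xa_x^\dagger$ and $a(\zeta)=\sum_x\zeta_xa_x$. We take the $\xi_i$ and $\zeta_i$ to be nonnegative vectors of norm at most one; this includes all single-site vectors. With $\Tr_n$ the trace over $n$-particle states, define
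\[
Z_n[O]=\Tr_n(O\e^{-\beta H}),\qquad Z[O]=\sum_nZ_n[O],\qquad Z_n=Z_n[1],\qquad Z=Z[1].
\]

\step{The noise}
Divide $\beta$ into an even number $M$ of steps of length $\epsilon=\beta/M$. The one-particle propagator $A=\e^{-\epsilon h}$ is positive definite and has nonnegative entries. Its Fock-space counterpart is $\Gamma=\e^{-\epsilon(H-\Phi)}$. One step of the Ito equation of \cite{PFW} applies $A$ and then multiplies the field at $x$ by a random factor $z_x$, with $\overline{z_x}=1$ and $\overline{(z_x-1)^2}=-\epsilon U_x$. In Fock space the average over this factor is the operator $\prod_x\overline{z_x^{\,n_x}}$.

We choose instead for $z_x$ the mean of $K_x=\lceil1/(\epsilon U_x)\rceil$ independent variables $\theta=2\e^{i\vartheta}$, where $\vartheta$ has density $(1+\cos\vartheta)/2\pi$. Then $\overline\theta=1$ and $\overline{\theta^m}=0$ for $m\ge2$, so that
\begin{equation}
\overline{z_x^{\,n}}=w_x(n)\equiv\frac{n!}{K_x^n}\binom{K_x}{n}=\prod_{i=0}^{n-1}\Bigl(1-\frac i{K_x}\Bigr).
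\label{w}
\end{equation}
The first two moments agree with the Ito ones to order $\epsilon$. With $D=\prod_xw_x(n_x)$, our approximation to $Z_n[O]$ is
\begin{equation}
Y_n[O]=\Tr_n\bigl[O(D\Gamma)^M\bigr],\qquad Y_n=Y_n[1].
\label{Y}
\end{equation}

\step{The permanent}
The number $w_x(n)$ is the probability that $n$ particles, choosing at random among $K_x$ places, all choose differently. We therefore give site $x$ a set of $K_x$ \emph{slots}, $Q=\sum_xK_x$ in all. Let $x(s)$ be the site of slot $s$, and put $c_s=K_{x(s)}^{-1/2}$.

Represent Fock states by polynomials in variables $X_x$, with $a_x^\dagger=X_x$ and $a_x=\partial/\partial X_x$. Then $\Gamma$ is the substitution $X_x\to\sum_yA_{yx}X_y$. Introduce commuting variables $\sigma_s$ with $\sigma_s^2=0$, and write $\sigma_S=\prod_{s\in S}\sigma_s$ for a set $S$ of slots. Let $\mathcal E$ be the substitution $X_x\to\sum_{s:\,x(s)=x}c_s\sigma_s$, and let $\mathcal F$ be the linear map $\sigma_S\to\prod_{s\in S}c_sX_{x(s)}$. By (\ref{w}), $\mathcal F\mathcal E=D$. The operator $T=\mathcal E\Gamma\mathcal F$ maps $\sigma_S$ to $\prod_{s\in S}\sum_{s'}B_{s's}\sigma_{s'}$, where $B_{s's}=c_{s'}A_{x(s')x(s)}c_s$. Hence
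\begin{equation}
T_{S'S}=\per B[S',S],\qquad Y_n[O]=\Tr_n\bigl[(\mathcal E\Gamma O\mathcal F)\,T^{M-1}\bigr],
\label{T}
\end{equation}
where $B[S',S]$ is the submatrix with rows $S'$ and columns $S$. The matrix $B$ is positive semidefinite. So is $T$, since its $n$-particle block is the compression of $B^{\otimes n}$ to symmetric tensors with distinct indices.

In $\mathcal E\Gamma O\mathcal F$, each $a(\zeta_i)$ removes one slot $s$ from $S$ with weight $c_s\zeta_{i,x(s)}$. Each $a^\dagger(\xi_i)$ contributes the factor $\sum_sc_s(A\xi_i)_{x(s)}\sigma_s$. We record this in a directed graph. It has $M$ layers of vertices $(t,s)$, $t=1,\dots,M$, and $k$ extra vertices $i=1,\dots,k$. Its edges and their weights are
\begin{equation}
\begin{array}{ll}
(t,s)\to(t,s):\ \ 1,\qquad\qquad & (t,s)\to(t+1,s'):\ \ B_{s's}\quad(M+1\equiv1),\\[1mm]
(M,s)\to i:\ \ c_s\zeta_{i,x(s)}, & i\to(1,s):\ \ c_s(A\xi_i)_{x(s)}.
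\end{array}
\label{graph}
\end{equation}
Let $W[O]$ be the weighted adjacency matrix, of order $MQ+k$. Its permanent is the total weight of all covers of the vertices by disjoint directed cycles. In a cover, call $(t,s)$ occupied if it does not use its loop, and let $S_t$ be the occupied set in layer $t$. Summing over the edges at fixed $S_1,\dots,S_M$ gives precisely the product of matrix elements in (\ref{T}). Thus
\begin{equation}
\per W[O]=\sum_nY_n[O],
\label{per}
\end{equation}
and $Y_n[O]$ is the weight of the covers with $|S_M|=n$. All weights are nonnegative.

\step{The error}
Fix $0<\delta<1$ and $p\ge0$, and choose integers
\begin{align}
N_*&\ge\max\Bigl\{L+\frac{(12+4\beta J)L}{\beta u},\ p+L+\ln k!+3\Bigr\},\label{Nstar}\\
M&\ge\frac2\delta\,\beta UN_*^2\,(8\beta J+4+\beta UN_*).\label{M}
\end{align}
We show that for every set $\mathcal N$ of particle numbers
\begin{equation}
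\Bigl|\sum_{n\in\mathcal N}Y_n[O]-\sum_{n\in\mathcal N}Z_n[O]\Bigr|\le\delta\sum_{n\in\mathcal N}Z_n[O]+\e^{-p}.
\label{err}
\end{equation}
Put $R=k!\,2^L\e^{-N_*}\le\e^{-p-3}$ and $\lambda=\epsilon UN_*$. By (\ref{M}), $\lambda\le1/2$.

Consider first $n>N_*$. The $n$-particle space has dimension at most $2^L\e^n$, and on it $\|O\|\le n^k\le k!\,\e^n$. We have $\sum_xn_x(n_x-1)\ge n^2/L-n$ and $1/K_x\ge\epsilon u/2$. Therefore the norms of both $\e^{-\beta H}$ and $(D\Gamma)^M$ are at most
\[
\exp\Bigl[\beta Jn-\frac{\beta u}4\Bigl(\frac{n^2}L-n\Bigr)\Bigr]\le\e^{-3n}.
\]
It follows that
\begin{equation}
\sum_{n>N_*}Z_n[O]\le R,\qquad\sum_{n>N_*}Y_n[O]\le R.
\label{tail}
\end{equation}

For $n\le N_*$ we compare matrices entry by entry in the occupation basis. For $0\le i<N_*$ we have $i/K_x\le1/2$, and also $0\le\epsilon U_x-1/K_x\le(\epsilon U)^2$. Hence $|\ln(1-i/K_x)+\epsilon U_xi|\le(\epsilon Ui)^2$. So the diagonal matrices $D$ and $\e^{-\epsilon\Phi}$ agree within a factor $\e^{\pm\eta/M}$, where $\eta=\beta\epsilon U^2N_*^3$.

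Let $H_\lambda$ be $H$ with all hopping amplitudes multiplied by $\e^\lambda$. Expand $\e^{-\epsilon H}$ and $\e^{-\epsilon\Phi}\Gamma$ in the hopping. Both become sums over the same histories, with nonnegative weights. They differ only in that $\Phi$ follows the history in the first, and is frozen at its final value in the second. One hop changes $\Phi$ by at most $UN_*$, so the two weights of a history with $j$ hops agree within $\e^{\pm j\lambda}$. This proves the entrywise inequalities
\begin{equation}
\e^{-\eta/M}\e^{-\epsilon H_{-\lambda}}\le D\Gamma\le\e^{\eta/M}\e^{-\epsilon H_\lambda}.
\label{sandwich}
\end{equation}

Let $G(\lambda)$ be the sum of $\Tr_n(O\e^{-\beta H_\lambda})$ over $n\in\mathcal N$ with $n\le N_*$. Since $O$ has nonnegative entries, the corresponding sum of the $Y_n[O]$ lies between $\e^{-\eta}G(-\lambda)$ and $\e^\eta G(\lambda)$. Moreover $G(\lambda)=\sum_jg_j\e^{j\lambda}$ with $g_j\ge0$, where $j$ counts hops. From $H_2\ge-8Jn$ we get $G(2)\le k!\,2^L\e^{(8\beta J+3)N_*}$. With $j_*=(8\beta J+4)N_*$ this gives $\sum_{j>j_*}g_j\e^j\le\e^{-j_*}G(2)\le R$, and so
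\[
G(\lambda)\le\e^{\lambda j_*}G(0)+R,\qquad G(-\lambda)\ge\e^{-\lambda j_*}\,[G(0)-R].
\]
Condition (\ref{M}) says that $\eta+\lambda j_*\le\delta/2$. The sectors $n\le N_*$ thus contribute an error of at most $\delta G(0)+2R$. Adding (\ref{tail}) proves (\ref{err}).

In particular $Y_n\to Z_n$ as $M\to\infty$, and
\begin{equation}
\langle O\rangle=\lim_{M\to\infty}\frac{\per W[O]}{\per W[1]}.
\label{rep}
\end{equation}
For $O=1$ the proof also applies when the sums are restricted to an arbitrary set of occupation patterns at the times $\beta/2$ and $\beta$. Indeed, (\ref{sandwich}) is entrywise, and a restriction only decreases the tails and $G(2)$. Since $Z\ge1$, the joint distribution of the occupation numbers in layers $M/2$ and $M$ is within $O(\delta+\e^{-p})$ of the exact one in total variation.

\step{The cost}
We use the theorem of Jerrum, Sinclair and Vigoda \cite{JSV}. Given a nonnegative rational matrix, their randomised algorithm estimates the permanent to relative error $\delta$ with probability at least $3/4$. It also samples permutations, with probabilities proportional to their weights, to total variation error $\delta$. The time is polynomial in the length of the input and in $1/\delta$. Repetition reduces the failure probability exponentially.

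Here $Q\le L(1+M/\beta u)$, so $W[O]$ has polynomial order. It suffices to know its entries to relative error $\delta/(MQ+k)$. They follow from the series $A=\e^{-\epsilon J}\sum_m\epsilon^m(J-h)^m/m!$, whose terms are nonnegative and in which every nonzero entry appears at an order $m<L$. By (\ref{per}) and (\ref{err}) we can therefore estimate $Z[O]$ to within $\delta Z[O]+\e^{-p}$ in polynomial time. (Here and below, constant factors are absorbed into $\delta$ and $p$.) Multiplying by the fraction of sampled covers with $|S_M|=N$ gives $Z_N[O]$ with the same absolute error.

This does not yet settle the canonical ensemble. The number $N$ might be exponentially improbable at every chemical potential, as happens inside a coexistence region. We now exclude this.

\step{An inequality between particle numbers}
We prove that for $1\le r\le N$
\begin{equation}
Z_{N-r}\,Z_{N+r}\le(N+1)^2Z_N^2.
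\label{ineq}
\end{equation}
It is enough to prove it for the $Y_n$ at large $M$. Cut the graph with $k=0$ open, so that it has layers $0,\dots,M$, called bottom for $t=0$ and top for $t=M$. Then $(T^M)_{S'S}$ is the total weight of the \emph{families} of vertex-disjoint paths from the bottom set $S$ to the top set $S'$. Call $|S|=|S'|$ the size of the family, and call the family closed if $S=S'$. Thus $Y_n$ is the weight of the closed families of size $n$.

Split each interior vertex into an incoming and an outgoing copy. Join the copies by an edge of weight one, to be used when no path visits the vertex. A family is then the same thing as a matching that covers all interior copies. The boundary vertices it covers are its bottom and top sets.

Take two closed families, with end sets $S$ and $\tilde S$ of sizes $N-r$ and $N+r$. The symmetric difference of the two matchings consists of alternating cycles and alternating paths. The ends of these paths are exactly the bottom and top copies of the slots in $\Delta=S\triangle\tilde S$. There are therefore $|\Delta|\le2N$ paths. When the two copies of each slot are identified, the paths link up into closed chains. Order the chains, and give each a starting slot and a direction, by a fixed rule that depends only on the symmetric difference. This lists the paths in a definite order.

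Now exchange the edges of the two matchings along the listed paths, one path at a time. An exchange produces two families again. It preserves both the product of their weights and their symmetric difference. It moves each of the two ends of the path from one family to the other, so it changes the sizes by at most one. After all exchanges the first family has size $N+r$. Hence there is a first step $m\le2N$ at which both families have size $N$. We stop there. The original pair can be recovered from the new pair and $m$, because the list of paths is unchanged. There are two cases.

If step $m$ completes a chain, both new families are closed. The original pairs of this kind have total weight at most $2NY_N^2$.

Otherwise exactly two slots have had only one of their copies moved: the starting slot of the current chain, and the slot just reached. In the first family one of them, $s$, occurs only at the bottom, and the other, $s'$, only at the top. In the second family their roles are reversed. The two slots identify the chain and the position on it, so the new pair determines $m$. The families of size $N$ with this defect have total weight $Y_N\gamma_{ss'}$, where
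\[
\gamma_{ss'}=\Tr_N\bigl(\sigma_s^+\sigma_{s'}^-T^M\bigr)/Y_N
\]
and $\sigma_s^\pm$ add or remove the slot $s$. Since $T$ is positive semidefinite, so is $\gamma$. Its trace is $N$, and hence $\Tr\gamma^2\le N^2$.

Adding the two cases,
\[
Y_{N-r}Y_{N+r}\le Y_N^2\Bigl(2N+\sum_{s\ne s'}\gamma_{ss'}\gamma_{s's}\Bigr)\le(2N+N^2)\,Y_N^2.
\]
This proves (\ref{ineq}). Its constant does not depend on the lattice, the temperature or the couplings.

\step{Fixed particle number}
Let $\phi_n=\ln Z_n$, and let $\hat\phi$ be its least concave majorant. With $c=\beta J+\ln L$,
\[
-\beta Jn-\beta Un^2/2\le\phi_n\le cn,\qquad\phi_0=0,
\]
and $\phi_n/n\to-\infty$. Given $N\ge1$, put $\nu=\hat\phi_N-\hat\phi_{N+1}$. Concavity and these bounds give
\[
|\nu|\le\Lambda\equiv(2N+1)c+\beta U(N+1)^2/2.
\]
By construction, $\phi_n+\nu n$ attains its maximum at two points $n_-\le N<n_+$.

Let $d_n\ge0$ be the amount by which $\phi_n+\nu n$ falls short of this maximum, and let $m$ maximise $d_n$ on $[n_-,n_+]$. If $d_m>0$, apply (\ref{ineq}) at $m$ with $r=\min(m-n_-,n_+-m)$. One of $d_{m\pm r}$ vanishes and the other is at most $d_m$, so $2d_m\le d_m+2\ln(m+1)$. In all cases, therefore, $d_N\le2\ln(n_++1)$.

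Raising the chemical potential by $\nu/\beta$ multiplies $Z_n$ by $\e^{\nu n}$. Take $N_*$ from (\ref{Nstar}) with $p=0$ and with $J+(\Lambda+1)/\beta$ in place of $J$. By (\ref{tail}), the sectors $n>N_*$ together weigh less than the vacuum. So $n_+\le N_*$, and the probability of finding $N$ particles satisfies
\begin{equation}
P_\nu(N)\ge(N_*+2)^{-3}.
\label{prob}
\end{equation}
A change of $\nu$ by at most $1/N_*$ lowers this bound by at most a factor $\e^2$. Thus some point of a grid of spacing $1/N_*$ in $[-\Lambda-1,\Lambda+1]$ has $P_\nu(N)\ge P_0\equiv\e^{-2}(N_*+2)^{-3}$.

We run the grand canonical algorithm at every grid point, with accuracy $\delta P_0N_*^{-k}$, and keep the point with the largest estimate of $P_\nu(N)$. This gives $Z_N$ to relative error $O(\delta)$, and canonical samples by rejection. By (\ref{tail}), $Z[O]\le2N_*^kZ$ at every grid point, so it also gives $Z_N[O]/Z_N$ to absolute error $O(\delta)$.

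\step{The continuum in one dimension}
Take $N$ bosons on a ring of unit circumference, with $\hbar=2m=1$. The Lieb--Liniger Hamiltonian \cite{LL} with a one-body operator $0\le V\le V_*$ is defined on symmetric functions $f\in H^1$ by the form
\[
q(f)^2=\|\nabla f\|^2+\Bigl\langle f,\sum_iV_if\Bigr\rangle+\kappa\sum_{i<j}I_{ij}(f),\qquad
I_{ij}(f)=\int_{x_i=x_j}|f|^2 ,
\]
with $\kappa>0$. For the moment $V$ is a trap $V(x)$ whose averages over intervals can be computed in polynomial time. No smoothness is needed.

Divide the ring into $L\ge3$ cells of length $\ell=1/L$. For functions $g$ that are constant on products of cells, define $q_\ell(g)$ in the same way, with two changes. Replace $\nabla$ by the vector $\nabla_\ell$ of difference quotients. Replace $I_{ij}$ by $I^\ell_{ij}(g)=\|C_{ij}g\|^2/\ell$, where $C_{ij}$ indicates that $x_i$ and $x_j$ lie in the same cell. This is the model (\ref{H}) with $u=U=\kappa/\ell$ and $J\le4L^2+V_*\sqrt L$.

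We use two linear maps, both of which preserve symmetry. The first sends $f$ to its cell average $g$. With $b=\|\nabla f\|$, we have $\|\nabla_\ell g\|\le b$, and $\|f-g\|\le\ell b$ by the Poincar\'e inequality on a cube. The second sends $g$ to its moving average $f$ over a window of width $\ell$ in each coordinate. With $b=\|\nabla_\ell g\|$, we have $\|\nabla f\|\le b$, and $\|f-g\|\le\ell\sqrt N\,b$ by averaging one coordinate at a time.

Let $\tilde f$ be $f$ with $x_i$ replaced by $x_j$. Then $I_{ij}(f)=\|C_{ij}\tilde f\|^2/\ell$. Integrating $\partial_if$ across a cell gives $\|C_{ij}(f-\tilde f)\|\le\ell\|\partial_if\|$. For either map, therefore,
\[
\bigl|I_{ij}(f)^{1/2}-I_{ij}^\ell(g)^{1/2}\bigr|\le2\sqrt{N\ell}\,b .
\]
The square roots of the two potential energies differ by at most $N\ell\sqrt{V_*}\,b$. By the triangle inequality, either map increases $q$ by at most a factor $1+\alpha$, where $\alpha^2=N^2\ell^2V_*+2\kappa N^3\ell$. It decreases the norm by at most $\ell\sqrt N\,q$. The min--max principle now shows that if $E<1/(N\ell^2)$ is an eigenvalue of either Hamiltonian, the other has an eigenvalue of the same index with
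\begin{equation}
E'\le E\,(1+\alpha)^2\bigl(1-\ell\sqrt{NE}\bigr)^{-2}.
\label{eig}
\end{equation}

It remains to discard high energies. The constant function shows that both ground-state energies are at most $E_*=NV_*+\kappa N^2/2$. In both models the one-particle kinetic energy at wave number $2\pi j$ is at least $16j^2$ (with $|j|\le L/2$ on the lattice). Comparison with free distinguishable particles gives $\Tr_N\e^{-\beta H/2}\le(1+\beta^{-1/2})^N$. Hence the eigenvalues above
\[
E_c=2E_*+\frac2\beta\Bigl[N\ln(1+\beta^{-1/2})+\ln\frac1\delta\Bigr]
\]
carry at most a fraction $\delta$ of either partition function. By (\ref{eig}), a polynomially large $L$ ensures $\beta(E'-E)\le\delta$ for all $E\le E_c$. Each partition function is then at least $(1-\delta)\e^{-\delta}$ times the other, and the lattice algorithm applies.

We may also add to $V$ the operator $\tau(1-|v\rangle\langle v|)$, where $0\le\tau\le1$ and $v\ge0$ is a normalised orbital with computable cell averages. The off-diagonal elements of $h$ stay nonpositive. The derivative of $\ln Z_N$ at $\tau=0$ is $\beta(\langle a^\dagger(v)a(v)\rangle-N)$, and its second derivative lies between $0$ and $\beta^2N^2$. A difference quotient with $\tau=\min(1,\delta/\beta N^2)$, evaluated to accuracy $\beta\tau\delta$ in $\ln Z_N$, gives the occupation of $v$ to error $O(\delta)$. Polarisation then gives the matrix elements of the one-body density matrix between such orbitals.

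\step{Main result}
We have proved the representation (\ref{rep}) with the error bound (\ref{err}), the inequality (\ref{ineq}), and the following. For the model (\ref{H}) there is a randomised classical algorithm, with running time polynomial in $L$, $\beta J$, $\beta U$, $1/\beta u$, $1/\delta$ and the length of the input, that succeeds with probability at least $3/4$ in each of these tasks.
\begin{itemize}
\item[(i)] In the grand canonical ensemble, it gives $Z$ to relative error $\delta$. It gives any average (\ref{O}) to within $\delta\langle O\rangle+\e^{-p}$, at a cost that is also polynomial in $k$ and $p$.
\item[(ii)] In the canonical ensemble, at a cost that is also polynomial in $N$, it gives $Z_N$ to relative error $\delta$. It gives any average (\ref{O}) of fixed order $k$ to absolute error $\delta$.
\end{itemize}
In both ensembles it samples the occupation numbers to total variation error $\delta$. Furthermore:
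\begin{itemize}
\item[(iii)] For the trapped one-dimensional gas in the continuum, $\ln Z_N$ and the occupation of any nonnegative orbital are obtained to error $\delta$, in time polynomial in $N$, $\beta^{\pm1}$, $\kappa^{\pm1}$, $V_*$ and $1/\delta$.
\end{itemize}

The same construction prepares the grand canonical Gibbs state on a quantum computer. Let $\mathbf n$ and $\mathbf m$ be occupation patterns. Since $\e^{-\beta H/2}$ is symmetric with nonnegative entries, the Gibbs state has the purification
\[
\sum_{\mathbf n,\mathbf m}\sqrt{\Pi(\mathbf n,\mathbf m)}\;|\mathbf n\rangle|\mathbf m\rangle,\qquad
\Pi(\mathbf n,\mathbf m)=\langle\mathbf n|\e^{-\beta H/2}|\mathbf m\rangle^2/Z .
\]
As shown after (\ref{rep}), $\Pi$ is close in total variation to the distribution of the occupation numbers in layers $M/2$ and $M$. Every marginal of the latter is a ratio of nonnegative permanents. To fix the occupation of site $x$ in a layer at the value $r$, delete $K_x-r$ of its slots, remove the loops from the others, and multiply by $\binom{K_x}r$.

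Estimate these marginals to relative error $\delta/L$. Make the failure probability so small that one random seed works for all of them with probability $1-\delta$; there are only exponentially many, so this has polynomial cost. With the seed fixed, the conditional probabilities are deterministic functions that can be computed reversibly. The method of Grover and Rudolph \cite{GR} then builds the state one occupation number at a time, with a distribution $\tilde\Pi$ within $O(\delta)$ of $\Pi$. Because $\|\sqrt\Pi-\sqrt{\tilde\Pi}\|_2^2\le\|\Pi-\tilde\Pi\|_1$, the Gibbs state is prepared to trace distance $O(\sqrt\delta)$ in polynomial time. This covers the Bose--Hubbard model of \cite{BRS} for either sign of the hopping, since their lattice is bipartite and the sign can be reversed by $a_x\to-a_x$ on one sublattice.

The sign condition on $h$ cannot be expected to be removable on general graphs. The ground-state energy at fixed $N$ differs from $-\beta^{-1}\ln Z_N$ by at most $\beta^{-1}N\ln L$, so (ii) yields it to inverse polynomial accuracy. With the opposite sign of the hopping, that problem is QMA-complete \cite{CGW}.

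\section{Quantum oscillator}

As a check we take the oscillator of \cite{PFW}, $H=\omega n+\kappa n(n-1)/2$. There the initial amplitude $\psi_0$ has density proportional to $\exp[-(\e^{\beta\omega}-1)|\psi_0|^2]$, which requires $\omega>0$. The weight of a trajectory is $\exp[-|\psi_0|^2(1-z)]$, where $z=\e^{\beta\kappa/2+i\vartheta}$ and $\vartheta$ is Gaussian. The integral of its modulus over $\psi_0$ equals
\[
\frac{\e^{\beta\omega}-1}{\e^{\beta\omega}-\e^{\beta\kappa/2}\cos\vartheta}
\]
when the denominator is positive, and is infinite otherwise. The average over trajectories thus converges absolutely only for $\kappa<2\omega$. The same condition is noted in \cite{PFW} for the Wigner function, and is circumvented there by modifying the one-mode average analytically.

In the graph (\ref{graph}) each layer has $K=\lceil M/\beta\kappa\rceil$ slots, and every edge between layers has weight $\e^{-\epsilon\omega}/K$. A cover with $n$ particles chooses $n$ slots in each layer, and one of $n!$ ways of joining them to those of the next. For $O=a^{\dagger k}a^k$ there is a further choice of the $k$ slots that feed the extra vertices. Hence
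\begin{equation}
\per W[O]=\sum_{n=k}^K\frac{n!}{(n-k)!}\Bigl[\binom Kn\frac{n!}{K^n}\Bigr]^M\e^{-\beta\omega n}
\ \longrightarrow\ \sum_{n=k}^\infty\frac{n!}{(n-k)!}\,\e^{-\beta\omega n-\beta\kappa n(n-1)/2},
\end{equation}
which is the exact Fock-space sum. The combination $n(n-1)$, which singles out the Ito calculus in \cite{PFW}, appears here because a particle cannot compete with itself for a slot. Summing over $k$ with the coefficients $(-|\xi|^2)^k/k!^2$ gives the characteristic function $\chi=\sum_n(Z_n/Z)\,{\rm L}_n(|\xi|^2)$, with ${\rm L}_n$ the Laguerre polynomials. This holds for every $\kappa>0$ and every real $\omega$, including negative frequencies.

For the oscillator, $Z_{N-r}Z_{N+r}/Z_N^2=\e^{-\beta\kappa r^2}$, in agreement with (\ref{ineq}). For $\kappa<0$ this ratio exceeds $(N+1)^2$ at low temperature, so the inequality does need repulsion.

In conclusion, a change of noise turns the imaginary-time stochastic representation of the repulsive Bose gas into a nonnegative permanent. This makes its thermal properties computable in polynomial time at all temperatures and couplings, also at fixed particle number. The polynomials have high degree, and we make no claim of a practical advantage over existing Monte Carlo codes. In two and three dimensions our results apply to each lattice regularisation of the contact interaction; a continuum limit has been proved only in one dimension. Whether the factor $(N+1)^2$ in (\ref{ineq}) can be replaced by one remains open.

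\begin{thebibliography}{99}
\bibitem{PFW} L. I. Plimak, M. Fleischhauer and D. F. Walls, Europhys. Lett. {\bf 43} (1998) 641.
\bibitem{CC} I. Carusotto and Y. Castin, J. Phys. B {\bf 34} (2001) 4589.
\bibitem{DDK} P. D. Drummond, P. Deuar and K. V. Kheruntsyan, Phys. Rev. Lett. {\bf 92} (2004) 040405.
\bibitem{FKSS} J. Fr\"ohlich, A. Knowles, B. Schlein and V. Sohinger, J. Stat. Phys. {\bf 180} (2020) 810.
\bibitem{Ceperley} D. M. Ceperley, Rev. Mod. Phys. {\bf 67} (1995) 279.
\bibitem{worm} N. V. Prokof'ev, B. V. Svistunov and I. S. Tupitsyn, Phys. Lett. A {\bf 238} (1998) 253.
\bibitem{JSV} M. Jerrum, A. Sinclair and E. Vigoda, J. ACM {\bf 51} (2004) 671.
\bibitem{TK} X.-H. Tong and T. Kuwahara, arXiv:2509.25572.
\bibitem{BRS} S. Becker, C. Rouz\'e and R. Salzmann, arXiv:2604.06077.
\bibitem{BG} S. Bravyi and D. Gosset, Phys. Rev. Lett. {\bf 119} (2017) 100503.
\bibitem{RT} C. Rayudu and J. Takahashi, arXiv:2509.21683.
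\bibitem{CL} X. Chen and K. Liu, arXiv:2610.06724.
\bibitem{Wei} D. Wei, arXiv:2609.26802.
\bibitem{Miao} T. Miao, arXiv:2611.04786, Appendix A.
\bibitem{HL} O. J. Heilmann and E. H. Lieb, Commun. Math. Phys. {\bf 25} (1972) 190.
\bibitem{JS} M. Jerrum and A. Sinclair, SIAM J. Comput. {\bf 18} (1989) 1149.
\bibitem{LL} E. H. Lieb and W. Liniger, Phys. Rev. {\bf 130} (1963) 1605.
\bibitem{GR} L. Grover and T. Rudolph, arXiv:quant-ph/0208112.
\bibitem{CGW} A. M. Childs, D. Gosset and Z. Webb, arXiv:1311.3297.
\end{thebibliography}

\end{document}
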